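\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\loc}{{\mathrm{loc}}}
\newcommand{\ul}[2]{\| #2 \|_{[#1]}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\par\smallskip}
\newtheorem*{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Global well-posedness for KdV with rough data that need not decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Korteweg--de Vries equation on the line is proved to be globally
well-posed in a Banach space that strictly contains $H^{-1}(\R)$. The space
contains $B^{-2/p}_{p,2}(\R)$ for all $2\le p\le\infty$, and hence $L^p(\R)$
for $2\le p<\infty$ and every bounded H\"older continuous function. Below the
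exponent $-2/p$, small data no longer control the local space-time integral
of the square of the solution.
\end{abstract}

\maketitle

\section{Introduction}

We study real solutions of the Korteweg--de Vries (KdV) initial value problem
\begin{equation}\label{kdv}
\left\{\begin{array}{ll}
q_t+q'''-3(q^2)'=0, & x\in\R,\\
q(0)=q_0,
\end{array}\right.
\end{equation}
where primes and $\p$ denote derivatives in $x$. Colliander, Keel, Staffilani,
Takaoka and Tao \cite{CKSTT1}, whose unknown is $-6q$, proved global
well-posedness in $H^s(\R)$ for $s>-\frac3{10}$. The range was extended to
$s>-\frac34$ in \cite{CKSTT2}, to $s=-\frac34$ in \cite{Guo,Kish}, and to
$s\ge-1$ by Killip and Vi\c{s}an \cite{KV}. No lower $s$ is possible
\cite{Mol}. The Fourier--Lebesgue spaces in which \eqref{kdv} itself is solved
in \cite{CCR} embed in $H^{-1}(\R)$.

Outside $H^{-1}(\R)$, the global results known to us ask for special structure
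or for high regularity. They treat periodic data \cite{KT}, white noise
\cite{KMV}, $H^{-1}$ perturbations of certain smooth backgrounds \cite{Lau},
data that vanish or decay at one end (for example \cite{GRR}), and smooth
ergodic data \cite{Kot}. Recent work of Zhang, described and extended in
\cite{KKZ}, covers all data with sufficiently many bounded derivatives; the
criterion in \cite{KKZ} uses twelve. Bounded solutions are unique when they
exist \cite{CKV}.

This paper proves global well-posedness in one space $X$ that contains
$H^{-1}(\R)$, the spaces $L^p(\R)$ with $2\le p<\infty$, and all bounded
H\"older continuous functions.

\head{The space $X$}

The letters $N,M,K,H$ denote dyadic numbers $\ge1$. Fix a smooth even
$\varphi$ equal to $1$ on $[-\frac54,\frac54]$ and supported in
$[-\frac32,\frac32]$. Let $P_{\le N}$ have symbol $\varphi(\xi/N)$, and put
$P_{>N}=1-P_{\le N}$, $P_1=P_{\le1}$ and $P_N=P_{\le N}-P_{\le N/2}$ for
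$N\ge2$. For $L\ge1$, with $I$ ranging over intervals, set
\[
\ul{L}{f}=\sup_{|I|=L}\|f\|_{L^2(I)},\qquad
\ul{L,t}{f}=\sup_{|I|=L}\|f\|_{L^2([0,t]\times I)} .
\]
We define $X$ to be the space of real tempered distributions with
\begin{equation}\label{X}
\|q\|_X^2=\sum_N N^{-2}\ul{N^2}{P_Nq}^2<\infty .
\end{equation}
Thus the mean square of $P_Nq$ is measured over the distance that waves of
frequency $N$ travel in unit time.

H\"older's inequality gives
$N^{-1}\ul{N^2}{P_Nq}\le N^{-2/p}\|P_Nq\|_{L^p}$, so
\[
B^{-2/p}_{p,2}(\R)\subset X,\qquad 2\le p\le\infty .
\]
The case $p=2$ is $H^{-1}(\R)$. It follows that $X$ contains $W^{s,p}(\R)$ for
$s>-\frac2p$, $2\le p<\infty$, and the bounded H\"older functions of any
positive order. By \eqref{cover} below, it contains the uniformly local
$H^s$ functions for $s>0$. By Parseval's identity, it contains the periodic
$L^2_\loc$ functions of every period.

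We use three properties of the norms $[L]$, all shared by the norms $[L,t]$.
First, convolution in $x$ is bounded by the $L^1$ norm of the kernel. Second,
\begin{equation}\label{cover}
\ul{L}{f}\le\ul{L'}{f}\le(2L'/L)^{1/2}\ul{L}{f},\qquad L\le L'.
\end{equation}
Third, for every $K$,
\begin{equation}\label{orth}
\ul{L}{f}^2\lesssim\ul{L}{P_{\le K}f}^2+\sum_{N>K}\ul{L}{P_Nf}^2 .
\end{equation}
To prove \eqref{orth}, fix an even Schwartz function $\chi$ with $\chi(0)=1$
and $\widehat\chi\ge0$ supported in $[-\frac14,\frac14]$. Then
$\chi\ge\frac12$ on $[-1,1]$. After multiplication by $\chi((x-x_0)/L)$, the
pieces of $f$ still have boundedly overlapping Fourier supports, and
Plancherel's theorem applies.

Write $\|q\|_*=\ul{1}{(\p+1)^{-1}q}$, so that $\|q\|_*\lesssim\|q\|_X$ by
\eqref{orth}. We say that $q_n\to q$ \emph{locally} if $\|q_n\|_*$ is bounded
and $(\p+1)^{-1}q_n\to(\p+1)^{-1}q$ in $L^2_\loc$.

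\head{The Gardner transform}

If $\kappa$ is a constant and
\begin{equation}\label{ric}
q=w'+\kappa w+w^2,
\end{equation}
then for smooth $w$ one has the identity of Miura and Gardner \cite{MGK},
\begin{equation}\label{miura}
\begin{gathered}
q_t+q'''-3(q^2)'=(\p+\kappa+2w)\,G_\kappa(w),\\
G_\kappa(w):=w_t+(w''-3\kappa w^2-2w^3)' .
\end{gathered}
\end{equation}
The \emph{Kato class} on $[0,T]$ consists of the functions
$w\in C([0,T];L^2_\loc)$ with
\[
\sup_t\ul{1}{w(t)}+\ul{1,T}{w'}<\infty .
\]
These satisfy $\ul{1,T}{w^2}<\infty$ by the Gagliardo--Nirenberg inequality.

A distributional solution $q\in L^2_\loc$ of KdV is \emph{admissible} on
$[0,T]$ if \eqref{ric} holds for some real $\kappa$ and some real $w$ in the
Kato class with $G_\kappa(w)=0$. In that case $\ul{1,T}{q}<\infty$, and
$t\mapsto q(t)$ is continuous for local convergence. A global solution is
admissible if both $q(t,x)$ and $q(-t,-x)$ are admissible on every $[0,T]$.
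This is a uniformly local version of the class used for the Gardner equation
by Klaus, Koch and Liu \cite{KKL}.

\begin{theorem}
For every $q_0\in X$, problem \eqref{kdv} has exactly one admissible global
solution. It belongs to $C(\R;X)$ and satisfies
\begin{equation}\label{growth}
\sup_{|t|\le T}\|q(t)\|_X\lesssim
T^{1/2}\|q_0\|_X\bigl(1+T\|q_0\|_X^2\bigr),\qquad T\ge1 .
\end{equation}
For every $T$, the map $q_0\mapsto q$ is continuous from $X$ to
$C([-T,T];X)$ and to $L^2_\loc(\R^2)$.

On the other hand, if $2\le p\le\infty$ and $s<-\frac2p$, there are Schwartz
data tending to $0$ in $B^s_{p,2}(\R)$ whose solutions satisfy
$\int_0^1\!\int_0^1q^2\,dx\,dt\to\infty$.
\end{theorem}

\begin{remark}
On $H^{-1}(\R)$ this flow is the flow of \cite{KV}, since both are continuous
extensions from Schwartz data. By Proposition \ref{uniq}(ii) below, it also
agrees with any bounded solution having the same data in $X$. For instance,
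the local solution in \cite{CKV} that starts from a sum of two incommensurate
square waves has a global admissible continuation. The flow commutes with
translations, so data whose translates are precompact in $X$ keep this
property for all time. This applies to all almost periodic H\"older data.

We do not claim that bounded data stay bounded, or that every $L^2_\loc$
distributional solution is admissible. Nor does $X$ contain white noise, all
periodic $H^{-1}$ data, or the growing data of \cite{KKZ}.
\end{remark}

We shall solve \eqref{ric} for $\kappa$ in
\[
\Sigma=\{\kappa\in\C:\ 4|\operatorname{Re}\kappa|\ge|\kappa|\ge4\}.
\]
Put $u_\kappa=(\p+\kappa)^{-1}q=k_\kappa*q$, where
$|k_\kappa(x)|\le e^{-|\kappa||x|/4}$. The resolvent identity
$u_\kappa=u_1+(1-\kappa)k_\kappa*u_1$ gives
$\ul{1}{u_\kappa}\lesssim\|q\|_*$ uniformly in $\kappa\in\Sigma$. Hence the
next statement applies to any bounded set of $q$ once $|\kappa|$ is large.

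\begin{proposition}[Inverting the Gardner transform]\label{gard}
There is $\e_0>0$ with the following property. Let $\kappa\in\Sigma$, and
suppose that $\ul{1}{u_\kappa}\le\e|\kappa|^{1/2}$ at all times considered,
where $\e\le\e_0$. Then \eqref{ric} has a unique solution $w=w_\kappa[q]$ with
$\ul{1}{w}\le2\e_0|\kappa|^{1/2}$. It is real if $\kappa$ is real, and for
all $L\ge1$,
\begin{gather}
\ul{L}{w-u_\kappa}\lesssim\e\ul{L}{u_\kappa},\label{g1}\\
\ul{L,t}{w^2}+\ul{L,t}{(w-u_\kappa)'}\lesssim\e\ul{L,t}{q},\label{g2}\\
|\kappa|\ul{L,t}{w}+\ul{L,t}{w'}+\ul{L,t}{u_\kappa'}\lesssim\ul{L,t}{q}.
\label{g3}
\end{gather}
Local convergence of $q$ implies $L^2_\loc$ convergence of $w$. If all
derivatives of $q$ in $(t,x)$ are bounded, the same is true of $w$. If such a
$q$ solves KdV, then $G_\kappa(w)=0$.
\end{proposition}

\head{An almost conservation property of \eqref{kdv}}

A smooth solution of $G_\kappa(w)=0$ satisfies Kato's identity \cite{Kato}:
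for $\phi\in C_c^\infty(\R)$,
\begin{equation}\label{kato}
\frac{d}{dt}\int\phi w^2\,dx=\int\phi'''w^2\,dx
-\int\phi'\bigl\{3(w')^2+4\kappa w^3+3w^4\bigr\}\,dx .
\end{equation}
By Proposition \ref{gard}, the linear expression $u_\kappa$ therefore obeys
the local conservation law of the Airy equation, up to a relative error of
order $\kappa^{-1/2}$. We combine four values of $\kappa$ to isolate the
frequencies $|\xi|\sim\kappa$, and we take $\phi$ to have width $T\kappa^2$.
The errors can then be summed over dyadic $\kappa\ge K$. All frequencies below
$K$ are measured together on a window of width $TK^2$. The resulting norm of
the data is bounded independently of $K$, so the errors are harmless for large
$K$.

\begin{remark}
Choosing a frequency threshold after the time $T$, so as to make an almost
conserved quantity effective, is the strategy of \cite{CKSTT1}. The use of
\eqref{kato} at $H^{-1}$ regularity is due to Buckmaster and Koch \cite{BK};
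see also \cite{KV,KKL}. Differences of conserved quantities at several
spectral parameters are used to localize in frequency in \cite{KVZ,HGKV}.
Spatial windows and uniformly local norms also appear in the recent work of
Klaus \cite{Kl} on defocusing NLS with bounded data.
\end{remark}

Set $\omega_N=\min(1,N/H)^{1/4}$ and
\[
\tau_H(q)^2=\sum_N\omega_NN^{-2}\ul{N^2}{P_Nq}^2 .
\]
As $H\to\infty$, $\tau_H$ tends to $0$ uniformly on compact subsets of $X$.
Recall that Schwartz data give global Schwartz solutions \cite{Kato}.

\begin{proposition}[A priori bounds]\label{apriori}
Let $q$ be a Schwartz solution with $\|q_0\|_X\le R$, and let $T\ge1$. Then
\begin{gather}
\sup_{0\le t\le T}\|q(t)\|_X\lesssim T^{1/2}R(1+TR^2),\qquad
\ul{1,T}{q}\le C(R,T),\label{ap1}\\
\sup_{0\le t\le T}\|P_{>H}q(t)\|_X+\ul{1,T}{P_{>H}q}
\le C(R,T)\bigl(\tau_H(q_0)+H^{-1/8}\bigr).\label{ap2}
\end{gather}
\end{proposition}

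\begin{proposition}[Uniqueness]\label{uniq}
{\rm(i)} Two admissible solutions on $[0,T]$ with the same initial value
coincide.

{\rm(ii)} A weakly continuous distributional solution on $[0,T]$ with
$\sup_t\ul{1}{q(t)}<\infty$ is admissible.
\end{proposition}

Under decay hypotheses, uniqueness at this regularity was proved in \cite{KKL}
for the Gardner equation, and by Ouyang \cite{Ouy} for Green solutions of KdV
in $C_tH^{-1}(\R)$. Our proof is different and uses no decay. Propositions
\ref{gard} and \ref{apriori}, together with the last assertion of the theorem,
are proved in Section 2. Proposition \ref{uniq} is proved in Section 3.

We now deduce well-posedness. By the symmetry $q(t,x)\mapsto q(-t,-x)$ and
Proposition \ref{uniq}, it suffices to work on $[0,T]$ with $T\ge1$. Fix $R$
and a sequence $\delta_H\to0$. Fix also a real $\kappa$ so large that
Proposition \ref{gard} applies to every $q$ obeying \eqref{ap1}. Let
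$\mathcal F$ be the set of weakly continuous distributional solutions that
obey \eqref{ap1}, obey \eqref{ap2} with $\delta_H$ in place of $\tau_H(q_0)$,
and satisfy $G_\kappa(w_\kappa[q])=0$. This set is invariant under
translations in $x$.

For $q\in\mathcal F$ and $t_1<t_2$, the equation and Bernstein's inequality
give, for any $M$,
\begin{align*}
\|P_{\le H}(q(t_2)-q(t_1))\|_{L^\infty}
&\lesssim_{H,R,T}(t_2-t_1)+\sup_{|I|=1}\int_{t_1}^{t_2}\!\!\int_Iq^2\\
&\lesssim_{H,R,T}C_M(t_2-t_1)+\ul{1,T}{P_{>M}q}^2 .
\end{align*}
So for each $H$, the functions $P_{\le H}q$ are uniformly bounded and
uniformly equicontinuous on $[0,T]\times\R$. By \eqref{ap2}, each
$q\in\mathcal F$ lies in $C([0,T];X)$. It is then admissible by Proposition
\ref{gard}.

By the Arzel\`a--Ascoli theorem, any sequence in $\mathcal F$ has a
subsequence $q_n$ such that $P_{\le H}q_n$ converges uniformly on compact sets
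for every $H$. By \eqref{ap2}, $q_n$ converges to some $q$ in
$L^2_\loc([0,T]\times\R)$, and $q_n(t)\to q(t)$ locally for each $t$. The
limit is weakly continuous, solves KdV and inherits the bounds. The functions
$w_\kappa[q_n]$ converge to $w_\kappa[q]$ in $L^2_\loc$ and are bounded in
$L^4_\loc$ by \eqref{g2}. They therefore converge in $L^3_\loc$, and
$G_\kappa(w_\kappa[q])=0$. Thus $q\in\mathcal F$.

Given $q_0\in X$, put $q_{0,n}=\chi(x/n)P_{\le n}q_0$ with $n$ dyadic. These
are Schwartz functions converging to $q_0$ as distributions. Since $\chi$ is
band-limited,
\[
\ul{N^2}{P_Nq_{0,n}}\lesssim\sum_{M\sim N}\ul{M^2}{P_Mq_0}.
\]
By Propositions \ref{gard} and \ref{apriori}, the corresponding solutions lie
in one set $\mathcal F$, with $R\sim\|q_0\|_X$ and $\delta_H\sim\tau_H(q_0)$.
A subsequential limit is an admissible solution with data $q_0$, and it obeys
\eqref{growth}.

Finally, suppose that $q_{0,n}\to q_0$ in $X$. The solutions $q_n$ and $q$
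again lie in one set $\mathcal F$. Suppose that for some $H$ the function
$P_{\le H}(q_n-q)$ does not tend to $0$ uniformly. Choose points $(t_n,x_n)$,
along a subsequence, at which it stays away from $0$. After passing to a
further subsequence, $q_n(\cdot,\cdot+x_n)$ and $q(\cdot,\cdot+x_n)$ converge
to two different members of $\mathcal F$ with the same initial value. This
contradicts Proposition \ref{uniq}. So $P_{\le H}(q_n-q)\to0$ uniformly for
each $H$, and \eqref{ap2} gives $q_n\to q$ in $C([0,T];X)$ and in the norm
$[1,T]$.

\section{Proof of the a priori bounds}

We first prove Proposition \ref{gard}. We then derive the almost conservation
law and apply it separately to high and low frequencies.

\head{Estimates for the Gardner transform}

Write $k=k_\kappa$ and $u=u_\kappa$. We have
\begin{equation}\label{sup}
\bigl\||k|*f\bigr\|_{L^\infty}\lesssim\sup_{|I|=1}\|f\|_{L^1(I)},\qquad
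\|k\|_{L^1}\lesssim|\kappa|^{-1}.
\end{equation}
Since $|k*(fg)|^2\le(|k|*|f|^2)(|k|*|g|^2)$, it follows that
\begin{equation}\label{bil}
\ul{L}{k*(fg)}\lesssim|\kappa|^{-1/2}\ul{1}{f}\ul{L}{g}.
\end{equation}
The same bound holds for $[L,t]$, with $\sup_t\ul{1}{f(t)}$ on the right.

Equation \eqref{ric} is equivalent to $w=u-k*w^2$. By \eqref{bil} and the
contraction principle, it has a unique solution in the stated ball, and
$\ul{1}{w}\le2\ul{1}{u}$. Put $e=w-u=-k*w^2$. Then \eqref{bil} gives
$\ul{L}{e}\lesssim\e\ul{L}{w}$, which implies \eqref{g1}. In the same way,
\[
\ul{L,t}{e}\lesssim\e\ul{L,t}{u}\lesssim\e|\kappa|^{-1}\ul{L,t}{q}.
\]
By \eqref{sup}, $\|e\|_{L^\infty}\lesssim\e^2|\kappa|$, and so
$\ul{L,t}{e^2}\lesssim\e^3\ul{L,t}{q}$. The identity $(\p+2\kappa)u^2=2uq$ and
\eqref{bil} give $\ul{L,t}{u^2}\lesssim\e\ul{L,t}{q}$. Now \eqref{g2} and
\eqref{g3} follow from $e'=-\kappa e-w^2$ and $u'=q-\kappa u$.

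The Picard iterates converge in the norm $[1]$, uniformly in $q$. Each iterate
is continuous from local convergence to $L^2_\loc$, because $k$ decays
exponentially. Hence so is $w$. The map $u\mapsto w$ is analytic in the norm
$[1]$, with bounded derivatives, and it commutes with translations. So if all
derivatives of $q$ are bounded, then all derivatives of $w$ are bounded in the
norm $[1]$, and hence in $L^\infty$.

For small $\e_0$ we have $2|\int_y^xw|\le\frac18|\kappa|(1+|x-y|)$. Solving
the first order equation shows that $\p+\kappa+2w$ is injective on bounded
functions, and that it has an inverse whose kernel satisfies
\begin{equation}\label{inv}
\bigl|(\p+\kappa+2w)^{-1}(x,y)\bigr|\le C_\kappa e^{-|x-y|/2}.
\end{equation}
The last claim of Proposition \ref{gard} now follows from \eqref{miura}.

\head{The almost conservation law}

Let $q$ be as in Proposition \ref{apriori}. The threshold $K\ge4$ will be
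chosen below. In the rest of this section, $\kappa$ and $N$ are dyadic and at
least $K$, unless stated otherwise. Put $L_N=TN^2$, $\Pi_K=P_{\le K}$, and
$\Pi_N=P_N$ for $N>K$. For $0\le t\le T$, define
\begin{gather*}
a_N(t)=N^{-1}\ul{L_N}{\Pi_Nq(t)},\qquad
b_N(t)=L_K^{-1/2}\ul{L_K,t}{\Pi_Nq},\\
A^2=\sum_{N\ge K}a_N^2,\qquad F(t)=L_K^{-1/2}\ul{L_K,t}{q},\qquad
Z(t)=\sup_{s\le t}A(s)+F(t).
\end{gather*}
The function $Z$ is continuous and nondecreasing. By \eqref{cover} and
\eqref{orth},
\begin{equation}\label{data}
Z(0)^2=A(0)^2\lesssim T\sum_{N\ge1}N^{-2}\ul{N^2}{P_Nq_0}^2\le TR^2,
\end{equation}
with a constant that does not depend on $K$. Also, by \eqref{orth},
\begin{equation}\label{F}
F(t)^2\lesssim\sum_{N>K}b_N(t)^2+\frac1T\int_0^ta_K^2\,ds .
\end{equation}

Let $\kappa_j=2^j\kappa$ for $0\le j\le3$, and define
\[
f_\kappa=\kappa^2\,\p\prod_{j=0}^3(\p+\kappa_j)^{-1}q
=\sum_{j=0}^3\alpha_ju_{\kappa_j}.
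\]
The partial fraction coefficients $\alpha_j$ are absolute constants. By
\eqref{cover}, we have $\ul{L_\kappa}{\Pi_Nq}\lesssim\max(N,\kappa)a_N$. On the
range of $\Pi_N$, the operators $\p$ and $(\p+\kappa_j)^{-1}$ act by
convolution with kernels of $L^1$ norm $O(N)$ and $O(1/\max(N,\kappa))$,
respectively. So \eqref{orth} gives
\begin{gather}
\ul{L_\kappa}{u_\kappa}\lesssim A,\label{uA}\\
\ul{L_\kappa}{f_\kappa}^2+\kappa^{-2}\ul{L_\kappa}{f_\kappa'}^2\lesssim
\tilde a_\kappa^2:=\sum_{N\ge K}
\min\Bigl(\frac N\kappa,\frac\kappa N\Bigr)^2a_N^2 .\label{fA}
\end{gather}
Conversely, dividing by the symbols on the support of $\Pi_\kappa$, we get
\begin{equation}\label{conv}
a_K\lesssim\ul{L_K}{u_K},\qquad
a_\kappa\lesssim\ul{L_\kappa}{f_\kappa},\quad
b_\kappa\lesssim L_K^{-1/2}\ul{L_K,t}{f_\kappa'}\quad(\kappa>K).
\end{equation}

Fix a smooth nondecreasing $\Theta$ that equals $0$ on $(-\infty,-2]$, equals
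$1$ on $[0,\infty)$, and has $\Theta'\ge\frac14$ on $[-\frac32,-\frac12]$. For
$x_0\in\R$, let
\[
\phi(x)=\Theta\Bigl(\frac{x-x_0}{L_K}\Bigr)
-\Theta\Bigl(\frac{x-x_0}{L_\kappa}-3\Bigr).
\]
Then $0\le\phi\le1$, $\phi=1$ on $[x_0,x_0+L_\kappa]$, and $\phi$ is supported
in an interval of length at most $5L_\kappa$. By \eqref{cover},
\begin{equation}\label{phi}
\int_0^t\!\!\int|\phi^{(j)}gh|\lesssim
L_K^{-1}\ul{L_K,t}{g}\ul{L_K,t}{h},\qquad j=1,2,3 .
\end{equation}

\begin{lemma}\label{acl}
There is an absolute constant $c>0$ such that the following holds. Suppose
that $Z(t)\le cK^{1/2}$, and let $f=f_\kappa$ or $f=u_\kappa$. Then, uniformly
in $x_0$,
\[
\Bigl|\int\phi f(t)^2-\int\phi f(0)^2+3\int_0^t\!\!\int\phi'(f')^2\Bigr|
\lesssim E_\kappa:=\kappa^{-1/2}Z(t)^3+\kappa^{-1}Z(t)^2 .
\]
\end{lemma}

\begin{proof}
We first prove the bound for $f=u:=u_{\kappa_j}$, $0\le j\le3$. By \eqref{uA},
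Proposition \ref{gard} applies on $[0,t]$ with $\e\sim\kappa^{-1/2}Z(t)$.
Integrate \eqref{kato} in time for $w=w_{\kappa_j}[q]$. At the two endpoints,
\eqref{g1} and \eqref{uA} give $\int\phi|w^2-u^2|\lesssim\e Z^2$. By
\eqref{phi}, \eqref{g2} and \eqref{g3},
\begin{gather*}
\int_0^t\!\!\int|\phi'|\Bigl\{|(w-u)'|\,|w'+u'|+|\kappa w|\,w^2+w^4\Bigr\}
\lesssim\e F^2,\\
\int_0^t\!\!\int|\phi'''|w^2\lesssim\kappa^{-2}F^2 .
\end{gather*}
This proves the claim for $u$.

Next write $v_j=u_{\kappa_j}$. Since $v_j'+\kappa_jv_j=q$ for every $j$,
\[
(\kappa_i+\kappa_j)v_iv_j=\kappa_iv_i^2+\kappa_jv_j^2
+\tfrac12\bigl((v_i-v_j)^2\bigr)' .
\]
Hence there are absolute constants $c_j$ such that
\[
f_\kappa^2=\sum_jc_jv_j^2+\beta(v)',\qquad
\beta(v)=\sum_{i,j}\frac{\alpha_i\alpha_j}{2(\kappa_i+\kappa_j)}(v_i-v_j)^2 .
\]
The same computation with $q'$ in place of $q$ gives
$(f_\kappa')^2=\sum_jc_j(v_j')^2+\beta(v')'$. The sums over $j$ are covered by
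the first case. After an integration by parts, the remaining terms are bounded
by
\[
\int|\phi'\beta(v)|\lesssim\kappa^{-1}Z^2
\qquad\text{and}\qquad
\int_0^t\!\!\int|\phi''\beta(v')|\lesssim\kappa^{-1}F^2,
\]
where we used \eqref{uA}, \eqref{phi} and \eqref{g3}.
\end{proof}

\head{High frequencies}

Assume that $Z(t)\le cK^{1/2}$, and apply the lemma to $f_\kappa$ with
$\kappa>K$. The positive part of $\phi'$ is at least $1/(4L_K)$ on an interval
of length $L_K$. The negative part is $O(1/L_\kappa)$ and is supported in an
interval of length $2L_\kappa$. By \eqref{fA}, the negative part contributes
at most $CT^{-1}\int_0^t\tilde a_\kappa^2\,ds$. Taking suprema over $x_0$ and
using \eqref{conv}, we obtain
\begin{equation}\label{high}
a_\kappa(t)^2+b_\kappa(t)^2\lesssim\tilde a_\kappa(0)^2
+\frac1T\int_0^t\tilde a_\kappa^2\,ds+E_\kappa .
\end{equation}

\head{Low frequencies and the choice of $K$}

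Apply the lemma to $u_K$. By \eqref{phi} and \eqref{g3}, the flux term is
$O(F^2)$. So \eqref{uA} and \eqref{conv} give
\begin{equation}\label{low}
a_K(t)^2\lesssim A(0)^2+F(t)^2+E_K .
\end{equation}
Sum \eqref{high} over $\kappa>K$, using
$\sum\tilde a_\kappa^2\lesssim A^2$. Insert the result in \eqref{F}, and then
use \eqref{low}. This yields
\[
Z(t)^2\lesssim A(0)^2+\frac1T\int_0^tZ^2\,ds
+\bigl(K^{-1/2}Z(t)+K^{-1}\bigr)Z(t)^2 .
\]
The last term can be absorbed if $c$ is small and $K$ exceeds an absolute
constant. By Gronwall's inequality and \eqref{data}, the assumption
$Z(t)\le cK^{1/2}$ then implies $Z(t)\le C_1T^{1/2}R$, where $C_1$ is
absolute.

Choose $K\sim1+TR^2$ large enough that also
$C_1T^{1/2}R\le\frac c2K^{1/2}$. A continuity argument gives
\begin{equation}\label{Z}
Z(T)\le C_1T^{1/2}R .
\end{equation}
For $N>K$ we have $N^{-1}\ul{N^2}{P_Nq}\le a_N$. For $1\le N\le K$ we have
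$N^{-1}\ul{N^2}{P_Nq}\lesssim(K/N)(a_K+a_{2K})$. Thus
$\|q(t)\|_X\lesssim KZ(T)$. Since also $\ul{1,T}{q}\le L_K^{1/2}Z(T)$, we have
proved \eqref{ap1}.

\head{Frequency tails}

For $H\le K$, the bound \eqref{ap2} follows from \eqref{ap1}. Let $H>K$, and
note that
\[
\sum_\kappa\omega_\kappa\min\Bigl(\frac N\kappa,\frac\kappa N\Bigr)^2
\lesssim\omega_N,\qquad
\omega_Ka_K^2+\sum_\kappa\omega_\kappa E_\kappa\le C(R,T)H^{-1/4}.
\]
Multiply \eqref{high} by $\omega_\kappa$, sum over $\kappa>K$, and apply
Gronwall's inequality. We find
\[
\sum_{N>K}\omega_N\bigl(a_N(t)^2+b_N(t)^2\bigr)
\lesssim T\tau_H(q_0)^2+C(R,T)H^{-1/4}.
\]
Since $\omega_N=1$ for $N\ge H$, this and \eqref{orth} give \eqref{ap2}.
Proposition \ref{apriori} is proved.

\head{Sharpness of the exponent}

Let $s<-\frac2p$. Choose $0<\theta<\frac1{10}$ with $\theta+s+\frac2p<0$, and
for large $N$ take
\[
q_0=N^\theta\chi(x/N^2)\cos(Nx).
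\]
Then $q_0=P_Nq_0$ and
$\|q_0\|_{B^s_{p,2}}\sim N^{\theta+s+2/p}\to0$. Apply the preceding argument
with $T=1$ and $R=\|q_0\|_X\sim N^\theta$. We have $K\sim N^{2\theta}<N$ and
$a_N(0)\sim N^\theta$, and \eqref{Z} gives $E_N\lesssim1$. By Lemma \ref{acl}
with $\kappa=N$, together with \eqref{phi} and \eqref{g3},
\[
\int\phi f_N(0)^2\lesssim\int\phi f_N(t)^2+F(1)^2+1,\qquad0\le t\le1 .
\]
The average over $t$ of the first term on the right is
$\lesssim N^{-2}\ul{N^2,1}{q}^2\lesssim F(1)^2$. Taking the supremum over
$x_0$ and using \eqref{conv}, we get
\[
N^{2\theta}\lesssim F(1)^2+1\lesssim\ul{1,1}{q}^2+1 .
\]
A suitable translate of $q$ therefore has
$\int_0^1\!\int_0^1q^2\gtrsim N^{2\theta}$. This is the last assertion of the
theorem.

\section{Proof of the uniqueness statement}

We compare the Weyl solutions of the Schr\"odinger operators attached to two
admissible solutions. A bilinear expression in them turns out to be an entire
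function of the energy that decays along five rays, and so it vanishes. This
use of the Phragm\'en--Lindel\"of principle is modelled on Bennewitz's proof of
the Borg--Marchenko theorem \cite{Ben}. For smoother solutions, the evolution
of Weyl solutions has been used to prove uniqueness before; see \cite{LY} and
the references there.

Given two solutions $w$ and $v$ of \eqref{ric} with the same $q$ and with
parameters $\mu$ and $\kappa$, we write
\[
r=w+\tfrac\mu2,\quad m=v+\tfrac\kappa2,\quad D=m-r,\quad
z_0=-\tfrac{\mu^2}4,\quad z=-\tfrac{\kappa^2}4,\quad\lambda=z-z_0 .
\]
Then
\begin{equation}\label{D}
q=r'+r^2+z_0=m'+m^2+z,\qquad D'+(m+r)D+\lambda=0 .
\end{equation}

\head{Changing the parameter}

\begin{lemma}\label{change}
Let $q$ be admissible, with parameter $\mu$ and Gardner solution $w$. For all
sufficiently large $\kappa\in\Sigma$, the function $v=w_\kappa[q]$ lies in the
Kato class and satisfies $G_\kappa(v)=0$. Moreover, $D$ is bounded and
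continuous on $[0,T]\times\R$.
\end{lemma}

\begin{proof}
Proposition \ref{gard} places $v$ in the Kato class. The claims about $D$
follow from \eqref{sup} and the formula
\begin{equation}\label{vw}
v-w=k_\kappa*\bigl((\mu-\kappa)w+w^2-v^2\bigr).
\end{equation}

Let $w_\delta$ be a mollification of $w$ in $(t,x)$, defined for
$\delta<t<T-\delta$. All its derivatives are bounded. We have
$G_\mu(w_\delta)=S'$, where
\[
S=3\mu\bigl((w^2)_\delta-w_\delta^2\bigr)
+2\bigl((w^3)_\delta-w_\delta^3\bigr).
\]
As $\delta\to0$, $S$ tends to $0$ in $L^1_\loc$, and
$\sup_{|I|=1}\iint_I|S|\,dx\,dt$ stays bounded.

Put $q^\delta=w_\delta'+\mu w_\delta+w_\delta^2$. Then $\|q^\delta(t)\|_*$ is
uniformly bounded, and $q^\delta(t)\to q(t)$ locally for $0<t<T$. So for large
$\kappa$, the function $v^\delta=w_\kappa[q^\delta]$ is defined and converges
to $v$ in $L^2_\loc$. By \eqref{vw}, $v^\delta-w_\delta$ is bounded uniformly
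in $\delta$. Hence $v^\delta$ is bounded in $L^4_\loc$ and converges to $v$ in
$L^3_\loc$.

Form $r$, $m$ and $D$ from $w_\delta$ and $v^\delta$. Two applications of
\eqref{miura} give
\[
(\p+2m)G_\kappa(v^\delta)=(\p+2r)S'.
\]
By \eqref{D}, $D'+2mD=D^2-\lambda$, and therefore
\[
(\p+2m)(S'-2DS)=(\p+2r)S'-2(D^2-\lambda)S .
\]
It follows that
\[
G_\kappa(v^\delta)=S'-2DS+2(\p+2m)^{-1}\bigl[(D^2-\lambda)S\bigr].
\]
Since $D$ is uniformly bounded, \eqref{inv} shows that the right side tends to
$0$ in distributions. Thus $G_\kappa(v)=0$.
\end{proof}

Part (ii) of Proposition \ref{uniq} is proved in the same way. In that case
$t\mapsto q(t)$ is continuous for local convergence, by Rellich's theorem. So
$v=w_\kappa[q]$ lies in the Kato class for large real $\kappa$. The
mollification $q_\delta$ solves KdV with forcing $S'$, where now
$S=3((q^2)_\delta-q_\delta^2)$. The functions $v^\delta=w_\kappa[q_\delta]$
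are uniformly bounded by \eqref{sup}, and they converge to $v$ in $L^2_\loc$.
With $m=v^\delta+\frac\kappa2$, we have
\[
G_\kappa(v^\delta)=S-(\p+2m)^{-1}[2mS]\to0
\]
in distributions. Hence $G_\kappa(v)=0$, and $q$ is admissible.

\head{Weyl solutions}

Let $q$ be admissible, let $\kappa\in\Sigma$ be large, and let
$v=w_\kappa[q]$. Fix $\eta\in C_c^\infty(0,1)$ with $\int\eta=1$, and set
\[
\vartheta_\kappa(t,x)=\int\eta(y)\int_y^xv(t,\xi)\,d\xi\,dy
+\int_0^t\!\!\int\bigl\{-\eta''v+\eta(3\kappa v^2+2v^3)\bigr\}\,dy\,ds .
\]
This function is continuous, and $\vartheta_\kappa(0,\cdot)$ depends only on
$q(0)$ and $\kappa$. Clearly $\vartheta_\kappa'=v$. Also
\[
\p_t\vartheta_\kappa=-v''+3\kappa v^2+2v^3,
\]
because the difference of the two sides is independent of $x$ by Lemma
\ref{change}, and its integral against $\eta$ is zero. We have
$\ul{1}{v}\lesssim\|q\|_*$ and $\ul{1,T}{q}<\infty$. So \eqref{g2} and
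\eqref{g3} give
\begin{equation}\label{theta}
|\vartheta_\kappa(t,x)|\le C(q,T)(1+|x|)
\quad\text{uniformly for large }\kappa\in\Sigma .
\end{equation}

Define $\log\psi_\kappa=\frac\kappa2x-\frac{\kappa^3}2t+\vartheta_\kappa$. Using
\eqref{D}, we obtain
\begin{equation}\label{psi}
(\log\psi_\kappa)'=m,\qquad
(\log\psi_\kappa)_t=-m''+2m^3+6zm=(2q+4z)m-q' .
\end{equation}

\head{Analytic continuation in the energy}

By Lemma \ref{change}, we may assume that $\mu$ is a large real number and
that $w=w_\mu[q]$. Put
\[
h=\log\psi_\mu,\qquad y=e^{-h}\psi_\kappa,\qquad\zeta=e^{2h}Dy,\qquad
Y_\kappa=\binom y\zeta .
\]
These functions are continuous. We claim that $Y=Y_\kappa$ satisfies
\begin{gather}
Y'=\begin{pmatrix}0&e^{-2h}\\-\lambda e^{2h}&0\end{pmatrix}Y,\label{Yx}\\
Y_t=\begin{pmatrix}4\lambda r&(2q+4z)e^{-2h}\\
-\lambda(2q+4z-4r')e^{2h}&-4\lambda r\end{pmatrix}Y .\label{Yt}
\end{gather}
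Equation \eqref{Yx} follows from $h'=r$, $y'=Dy$ and \eqref{D}. For
\eqref{Yt}, the identities \eqref{psi} give
\[
h_t=(2q+4z_0)r-q',\qquad
(\log y)_t=\sigma:=(2q+4z)D+4\lambda r,\qquad D_t=\sigma' .
\]
Each of $h$, $\log y$ and $D$ is continuous and has its $x$ derivative in
$L^2_\loc$. Each has a time derivative of the form $g'+\tilde g$, with
$g\in L^2_\loc$ and $\tilde g\in L^1_\loc$. Mollification shows that the chain
rule holds for such functions, provided that a product $\Psi g'$ is read as
$(\Psi g)'-\Psi'g$. Thus $y_t=\sigma y$, which is the first row of \eqref{Yt}.
For the second row,
\begin{align*}
\zeta_t&=e^{2h}y\,\bigl\{\sigma'+D(2h_t+\sigma)\bigr\}\\
&=e^{2h}y\,\bigl\{(2q+4z)(D'+D^2)+4\lambda r'+(4q+8z_0+4\lambda)rD\bigr\}\\
&=e^{2h}y\,\bigl\{-\lambda(2q+4z-4r')-4\lambda rD\bigr\}.
\end{align*}
The terms containing $q'$ cancel in the second line, and the third line uses
$D'+D^2=-\lambda-2rD$.

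Let $x_0$ be a Lebesgue point of the map
$x\mapsto(q,r,r')(\cdot,x)\in L^1(0,T)^3$. Almost every point qualifies, and
the choice does not involve $\kappa$. Since $Y$ and $h$ are continuous,
\eqref{Yt} holds in integrated form on the line $x=x_0$. Solving first
\eqref{Yt} on that line and then \eqref{Yx} at time $t$, we get
\begin{equation}\label{U}
Y_{\pm\kappa}(t,x)=U(t,x;z)\,Y_{\pm\kappa}(0,x_0),
\end{equation}
with the same matrix $U$ for both signs. The coefficients of the two ordinary
differential equations are integrable, and they are polynomials in $z$ of
degree at most two. So for fixed $(t,x)$, the matrix $U$ is an entire function
of $z$, and $\|U\|\le e^{C(1+|z|^2)}$.

Let $m_{\pm}=w_{\pm\kappa}[q]\pm\frac\kappa2$. The Wronskian
\[
W=-\det(Y_\kappa,Y_{-\kappa})=\psi_\kappa\psi_{-\kappa}(m_+-m_-)
\]
is independent of $x$, by \eqref{Yx}. Integrate the identity
\[
We^{-\vartheta_\kappa-\vartheta_{-\kappa}}
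=\kappa+w_\kappa[q]-w_{-\kappa}[q]
\]
over $0\le x\le1$, and use \eqref{theta}. For large $\kappa\in\Sigma$, this
gives
\begin{equation}\label{W}
|W(t)|\ge c(q,T)|\kappa|,\qquad0\le t\le T .
\end{equation}

\head{Comparison of two solutions}

Let $q_1$ and $q_2$ be admissible, with $q_1(0)=q_2(0)$. Use the same $\mu$
and $x_0$ for both, and attach an index $j$ to the objects built from $q_j$.
The vectors $Y_{j,\pm\kappa}(0,x_0)$ do not depend on $j$, and so neither does
$W_j(0)$.

Fix $(t,x)$. Let $\Phi(z)$ be the determinant whose rows are the first rows of
$U_1(t,x;z)$ and $U_2(t,x;z)$. Then $\Phi$ is entire of order at most $2$. By
\eqref{U},
\begin{equation}\label{Phi}
-W(0)\,\Phi(-\kappa^2/4)=e^{-h_1-h_2}
\bigl(\psi_{1,\kappa}\psi_{2,-\kappa}-\psi_{1,-\kappa}\psi_{2,\kappa}\bigr).
\end{equation}
In each product on the right, the factors
$\exp(\pm(\frac\kappa2x-\frac{\kappa^3}2t))$ cancel. So \eqref{theta} and
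\eqref{W} give $\Phi(-\kappa^2/4)=O(|\kappa|^{-1})$ as $\kappa\to\infty$ in
$\Sigma$.

The rays $\arg\kappa=0,\pm\frac\pi5,\pm\frac{2\pi}5$ eventually lie in
$\Sigma$. Their images in the $z$ plane divide it into five sectors of opening
$\frac{2\pi}5<\frac\pi2$. By the Phragm\'en--Lindel\"of principle, $\Phi$ is
bounded in each sector. It is therefore constant, and the constant is $0$.

Now fix one large real $\kappa$. By \eqref{Phi}, we have
$\psi_{1,\kappa}/\psi_{1,-\kappa}=\psi_{2,\kappa}/\psi_{2,-\kappa}$ at every
$(t,x)$. Taking logarithmic derivatives in $x$ shows that
$\Delta=m_{j,+}-m_{j,-}$ does not depend on $j$. By \eqref{W}, $\Delta$ never
vanishes, and $\psi_{j,\kappa}\psi_{j,-\kappa}=W_j(t)/\Delta$. A second
logarithmic derivative shows that $m_{j,+}+m_{j,-}=-\Delta'/\Delta$ does not
depend on $j$ either. Hence $m_{1,+}=m_{2,+}$, and $q_1=q_2$ by \eqref{D}.
This proves Proposition \ref{uniq} and completes the proof of the theorem.

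\end{document}
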